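\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title[Torsion over the $\Z_p$-extension of $\Q$]{Torsion of Elliptic Curves Defined over the $\Z_p$-Extension of $\Q$ for Almost All $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Q_{\infty,p}$ be the $\Z_p$-extension of $\Q$, and let $E$ be any elliptic curve defined over this field. For a set of primes $p$ of density one, we show that the prime-to-$p$ torsion of $E(\Q_{\infty,p})$ is one of Mazur's fifteen groups whenever $E$ does not have good ordinary reduction above $p$. In the ordinary case the same holds up to a single factor $\Z/N\Z$, with $N$ prime and $p^{1-\delta}<N\le(1+\sqrt p)^2$, which we are not able to exclude. The upper bound on $N$ holds for every large $p$.
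\end{abstract}

\maketitle

\section{Introduction and Notation}

An elliptic curve over a number field has a finite torsion subgroup, and Merel \cite{merel} bounded its order in terms of the degree of the field. Over $\Q$, Mazur \cite{mazur77} showed that the set $\Phi(1)$ of groups that occur consists of
\[
\begin{array}{ll}
\Z/M\Z, & M=1,\dots,10,12,\\
\Z/2\Z\times\Z/2M\Z, & M=1,2,3,4.
\end{array}
\]

Over a field of infinite degree Merel's bound gives no information. A basic example is the $\Z_p$-extension $\Q_{\infty,p}$ of $\Q$. Each elliptic curve over this field has finite torsion, by a theorem of Ribet \cite{ribet}. For curves that come from $\Q$ the possible groups are known.

\begin{theorem}[Chou, Daniels, Krijan, Najman \cite{cdkn}, Theorem 1.1]\label{thm:cdkn}
If $E$ is defined over $\Q$ and $p\ge5$, then $E(\Q_{\infty,p})_\tors=E(\Q)_\tors$.
\end{theorem}

For curves defined over $\Q_{\infty,p}$ itself, one has to find the $\Q_{\infty,p}$-points of every modular curve $X_1(N)$. A single modular curve can often be treated by Iwasawa theory. Thorne \cite{thorne} did so for $X_0(15)$ and a curve isogenous to it, for all $p$, in his proof that elliptic curves over $\Q_{\infty,p}$ are modular. For a classification, $N$ and $p$ must vary together. We prove the following.

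\begin{theorem}\label{thm:main}
Let $0<\delta<1/2$. There is a set of primes $p$ of density one with the following property. For every elliptic curve $E$ over $\Q_{\infty,p}$, the prime-to-$p$ part of $E(\Q_{\infty,p})_\tors$ is isomorphic to one of the groups
\[
\begin{array}{ll}
T, & T\in\Phi(1),\\
T\times\Z/N\Z, & T\in\Phi(1),\ N\text{ prime},\ p^{1-\delta}<N\le(1+\sqrt p)^2 .
\end{array}
\]
A group in the second row can occur only if $E$ has good ordinary reduction at the prime above $p$.
\end{theorem}

Thus, for almost all $p$, Mazur's classification holds away from $p$ for every curve with bad or supersingular reduction. The upper bound needs no exceptional set of primes.

\begin{theorem}\label{thm:upper}
For every sufficiently large prime $p$ and every elliptic curve $E$ over $\Q_{\infty,p}$, each prime dividing $\#E(\Q_{\infty,p})_\tors$ is at most $(1+\sqrt p)^2$.
\end{theorem}

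These results fall short of a complete classification. We expect that the second row of Theorem \ref{thm:main} never occurs for large $p$, but we do not prove this. We also prove nothing about points of order $p$. The constants are not made explicit.

Throughout, $p\ge5$ is prime and $F=\Q_{\infty,p}$. Let $F_n$ be the subfield of degree $p^n$. It is totally real, and $p$ is totally ramified in it. We write $\p$ for the prime above $p$. We identify $G_n=\Gal(F_n/\Q)$ with $(\Z/m\Z)^\times/U$, where $m=p^{n+1}$ and $U$ is the subgroup of order $p-1$. For $n\ge1$, the faithful characters of $G_n$ are the primitive Dirichlet characters modulo $m$ that are trivial on $U$.

All newforms $f=\sum a_k(f)q^k$ have weight $2$. We write $K_f$ for the coefficient field of $f$, and $A_f$ for the associated abelian variety. We put $e(z)=e^{2\pi iz}$. The letter $\eps$ denotes an arbitrarily small positive number, on which implied constants may depend.

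Section \ref{sec:values} shows how nonzero central values force points of modular curves to descend in the tower. Section \ref{sec:twists} produces many such values, uniformly in $p$, $N$ and $n$. Section \ref{sec:bounding} treats torsion primes $N\ge p^{3/7}$ and proves Theorem \ref{thm:upper}. Section \ref{sec:eliminating} treats the smaller primes and the composite orders, and completes the proof of Theorem \ref{thm:main}. Section \ref{sec:examples} contains examples.

\section{Central Values}\label{sec:values}

Our information about Mordell--Weil groups comes from the following results.

\begin{theorem}[Kato \cite{kato}, Theorem 14.2; Shimura \cite{shimura}]\label{thm:kato}
Let $f$ be a newform and $\psi$ a character of $G_n$, with $L(f,\psi,1)\ne0$.
\begin{enumerate}
\item The joint eigenspace of the Hecke algebra and $G_n$ in $A_f(F_n)\otimes\C$ attached to $(f,\psi)$ is zero.
\item We have $L(f^\iota,\psi^\iota,1)\neq0$ for every automorphism $\iota$ of $\C$.
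\end{enumerate}
\end{theorem}

Conventions for labelling the eigenspaces differ by complex conjugation of $f$ or $\psi$, and this will not matter. In (2) the form and the character are conjugated together. So one nonzero value gives $L(f,\psi',1)\neq0$ for all conjugates $\psi'$ of $\psi$ when $K_f\cap\Q(\mu_{p^\infty})=\Q$, but we cannot conclude this in general.

\begin{lemma}\label{lem:inject}
Let $B/\Q$ be an abelian variety with good reduction at $p$. Then reduction modulo $\p$ is injective on $B(F_n)_\tors$.
\end{lemma}

\begin{proof}
The kernel is a finite $p$-group on which the $p$-group $G_n$ acts. If it were nonzero, it would contain a nonzero point of $B(\Q)$. But the formal group of $B$ over $\Z_p$ has no torsion, since $p>2$.
\end{proof}

The next two propositions are forms of Mazur's formal immersion argument \cite{mazur78}. Both use the following fact \cite[Corollary 1.1]{mazur78}. Suppose that $J\to B$ is a surjection of abelian varieties over $\Q$ with connected kernel and good reduction at $p$. Then the cotangent module of $B$ over $\Z_p$ is a direct summand of that of $J$. For $n\ge1$, let $\tau$ be a generator of $\Gal(F_n/F_{n-1})$.

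\begin{proposition}\label{prop:all}
Let $X=X_0(M)$ or $X_1(M)$, of genus $g$, with $p\nmid M$. Suppose that $p>2g$, or that $X=X_1(N)$ with $N<p$ prime. Let $n\geq1$, and let $f$ be a newform of level $M$ on $X$ such that $L(f,\psi,1)\ne0$ for every faithful character $\psi$ of $G_n$. Then $X(F_n)=X(F_{n-1})$.
\end{proposition}

\begin{proof}
Take $A_f$ to be a quotient of the Jacobian with connected kernel. Suppose that $x\in X(F_n)$ and $x^\tau\ne x$. The class of $x^\tau-x$ has components only at faithful characters. By Theorem \ref{thm:kato} its image in $A_f$ is torsion. It reduces to zero because $\p$ is totally ramified, so it is zero by Lemma \ref{lem:inject}.

The $p$ distinct points $x^{\tau^i}$ therefore lie in one residue disc and have the same image in $A_f$. Pull back a local coordinate vanishing at this image. We obtain an integral power series with $p$ zeros in the disc. By Weierstrass preparation, its reduction vanishes to order at least $p$. Hence every differential on $X_{\F_p}$ coming from $A_f$ vanishes to order at least $p-1$ at the reduction $\bar x$. There are nonzero such differentials, so $p-1\le2g-2$.

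If $X=X_1(N)$, this space of differentials is stable under the diamond operators. The orbit of $\bar x$ under them has at least $(N-1)/6$ points. Thus
\[
(p-1)(N-1)/6\le 2g-2=(N-1)(N-11)/12,
\]
which is impossible for $N<p$.
\end{proof}

Near a cusp, a single nonzero value is enough.

\begin{proposition}\label{prop:cusp}
Let $N\ne p$ be prime and $n\ge1$. Suppose that $L(f,\psi,1)\ne0$ for one newform $f$ on $\Gamma_1(N)$ and one faithful character $\psi$ of $G_n$. Then every $x\in X_1(N)(F_n)$ that reduces to a cusp modulo $\p$ is defined over $F_{n-1}$.
\end{proposition}

\begin{proof}
Put $G=G_n$ and $J=J_1(N)$, and let $\T$ be the Hecke algebra. The algebra $\T\otimes\Q[G]$ is a product of fields. Its factors decompose $J^G=J\otimes\Z[G]$ up to isogeny. Let $B$ be the quotient of $J^G$, with connected kernel, that retains the factors on which $\tau=1$ and the factor attached to $(f,\psi)$. By Theorem \ref{thm:kato}, the point
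\[
y=\sum_{\sigma\in G}(x^{\tau\sigma}-x^\sigma)\otimes\sigma^{-1}
\]
has torsion image in $B$. It reduces to zero, so its image is zero by Lemma \ref{lem:inject}.

Let $\Omega=H^0(X_1(N)_{\Z_p},\Omega^1)$. The cotangent module $\mathcal M$ of $B$ is a saturated $\Z_p[G]$-submodule of $\Omega\otimes\Z_p[G]$. We write its elements as families $(\omega_\sigma)$. It contains all the $\tau$-invariant families. Hence it is the preimage of a nonzero saturated $\mathcal O$-submodule of $\Omega\otimes\mathcal O$, where
\[
\mathcal O=\Z_p[G]/(1+\tau+\dots+\tau^{p-1})\cong\Z_p[\mu_{p^n}].
\]
Since $\mathcal O$ is a discrete valuation ring, this submodule is a direct summand. It is therefore nonzero modulo the maximal ideal. In other words, the sums $\sum_\sigma\omega_\sigma$ with $(\omega_\sigma)\in\mathcal M$ give a nonzero subspace of $\Omega/p\Omega$.

This subspace is stable under every endomorphism of $J$ lying in $\T\otimes\Q$. As $N$ is prime, these include the diamond operators, all the $T_k$, and their transposes. Let $c$ be the cusp over $\Z_p$ with the same reduction as $x$. The cusp $c$ is carried to $\infty$ by a diamond operator, possibly followed by the Atkin--Lehner involution. So the $q$-expansion principle and the formula $a_1(T_k\omega)=a_k(\omega)$ give $(\omega_\sigma)\in\mathcal M$ such that $\sum\omega_\sigma$ does not vanish at $c$ modulo $p$.

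Choose a formal coordinate on $B$ with differential $(\omega_\sigma)$ at the origin. Pull it back by the map $(x_\sigma)\mapsto\sum(x_\sigma-c)\otimes\sigma^{-1}$. In terms of a local parameter at $c$, we get a series
\[
\varphi=\sum_\sigma b_\sigma t_\sigma+(\text{higher terms})\in\Z_p[[t_\sigma:\sigma\in G]],
\qquad \sum_\sigma b_\sigma\in\Z_p^\times .
\]
Let $t$ be the parameter of $x$, and put $s=t^\tau-t$. Since $G$ is a $p$-group and $\p$ is totally ramified, $s^\sigma\equiv s\pmod{\p s}$ for all $\sigma$. The vanishing of the image of $y$ now gives
\[
0=\varphi\bigl((t^{\tau\sigma})_\sigma\bigr)-\varphi\bigl((t^{\sigma})_\sigma\bigr)\equiv s\sum_\sigma b_\sigma\pmod{\p s}.
\]
Hence $s=0$, and $x^\tau=x$.
\end{proof}

To use Proposition \ref{prop:all} we must limit the ramification in the fields $K_f$.

\begin{lemma}\label{lem:disc}
Let $N$ be prime, let $\Gamma=\Gamma_0(N)$ or $\Gamma_1(N)$, and let $g=\dim S_2(\Gamma)$. Then
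\[
\sum_f\log|\operatorname{disc}K_f|\ll g\log N,
\]
where $f$ runs over the Galois orbits of newforms on $\Gamma$.
\end{lemma}

\begin{proof}
A form in $S_2(\Gamma)$ is determined by its first $N^2$ coefficients. So there are $k_1,\dots,k_g\le N^2$ for which the matrix $(a_{k_i}(f))$, with $f$ running over all the newforms, is invertible. The $T_{k_i}$ span a lattice in the maximal order of $\prod K_f$. Its discriminant is the square of the determinant of that matrix, whose entries are $N^{O(1)}$.
\end{proof}

\section{Twists of $p$-Power Order}\label{sec:twists}

Let $\mathcal F(N,p,n)$ be the set of newforms $f$ on $\Gamma_1(N)$ such that $L(f,\psi,1)\ne0$ for some faithful character $\psi$ of $G_n$. This section proves the following.

\begin{theorem}\label{thm:count}
Let $p$ be sufficiently large, let $N\ge p^{3/7}$ be a prime different from $p$, and let $n\ge1$. Then
\[
\#\mathcal F(N,p,n)\gg N^{2-\eps}/Q,\qquad\text{where}\quad Q=1+(p/N)^{1/2}+pN^{-3/2},
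\]
uniformly in $n$.
\end{theorem}

We average over the conjugates of $\psi$, as in Rohrlich \cite{rohrlich}, and over $f$ with a Poincar\'e series, as in Duke \cite{duke}. We estimate the first moment along the geodesics defining the modular symbols. The exponent $3/7$ is smaller than $1/2$ thanks to a bound for Heilbronn sums. Section \ref{sec:eliminating} needs this.

Write $\|h\|^2=\int_{\Gamma_1(N)\backslash\mathbb H}|h|^2\,dx\,dy$. We begin with a simple large sieve inequality. See \cite{il} for a finer study of this family.

\begin{lemma}\label{lem:sieve}
For $h=\sum c(k)q^k\in S_2(\Gamma_1(N))$ and $Y\ge1$,
\[
\sum_{k\le Y}\frac{|c(k)|^2}{k}\ll\Delta(Y)\|h\|^2,\qquad \Delta(Y)=1+(Y/N)^{1/2}+Y/N^2 .
\]
\end{lemma}

\begin{proof}
The left side is $\ll\int_{1/Y}^\infty\int_0^1|h|^2\,dx\,dy$. We count how often this strip covers a point $z$ of the modular curve. Let $y_0(z)$ be the largest imaginary part in the $\mathrm{SL}_2(\Z)$-orbit of $z$. The lattice $\Lambda=(\Z z+\Z)/\sqrt{\operatorname{Im}z}$ has covolume $1$ and minimum $y_0^{-1/2}$. The number of coverings is at most the number of points of a coset of $N\Lambda$ in a disc of radius $\sqrt Y$. This is
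\[
\ll1+\sqrt{Yy_0}/N+Y/N^2 .
\]
Every cusp has width at most $N$, so the Fourier expansions at the cusps give $\int y_0|h|^2\,dx\,dy\ll N\|h\|^2$. The lemma follows by Cauchy's inequality.
\end{proof}

In particular, for any numbers $\beta(k)$,
\begin{equation}\label{eq:dyadic}
\Bigl|\sum_{Y/2<k\le Y}\frac{c(k)\beta(k)}k\Bigr|^2\ll\|h\|^2\,\frac{\Delta(Y)}Y\sum_{k\le Y}|\beta(k)|^2 .
\end{equation}

Recall that $m=p^{n+1}$. A star denotes a sum over $0<a<m$ with $p\nmid a$, and a bar denotes an inverse modulo $m$. Put
\begin{gather*}
H(a)=\sum_{u\in U}e\Bigl(-\frac{au}m\Bigr),\\
w(k)=\frac1m\sideset{}{^*}\sum_aH(a)\,e\Bigl(\frac{ka}m\Bigr),\qquad
\kappa(k)=\frac1m\sideset{}{^*}\sum_aH(a)\,e\Bigl(-\frac{k\,\overline{aN}}m\Bigr).
\end{gather*}
Evaluating Ramanujan sums gives
\begin{equation}\label{eq:w}
w(k)=\mathbf 1[k^{p-1}\equiv1\bmod m]-p^{-1}\,\mathbf 1[k^{p-1}\equiv1\bmod m/p].
\end{equation}

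\begin{lemma}\label{lem:sums}
The following estimates hold for $Y\geq1$.
\begin{enumerate}
\item $m^{-1}\sum_{a\bmod m}|H(a)|^4\ll p^{5/2}$.
\item $|\kappa(k)|\le2pm^{-1/2}$ and $\kappa(k)\ll p^{-1/8}$.
\item A coset of $U$ contains $\ll Y^\eps\bigl(p^{1/2}+Y(p/m)^{1/2}\bigr)$ positive integers $k\le Y$.
\item For $\beta=w$ or $\kappa$, we have $\sum_{k\le Y}|\beta(k)|^2\ll\min(Y,p)+pY/m$.
\item $\sum_{k\le Y}|\kappa(k)|^2\ll Y^\eps\bigl(\min(Yp^{-1/4},p^{1/2})+Yp^{-1/2}\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m=p^2$, Heath-Brown and Konyagin \cite[Theorem 2]{hbk} proved that
\begin{equation}\label{eq:hbk}
\sum_{a\in(\Z/p^2\Z)^\times/U}|H(a)|^4\ll p^{7/2}.
\end{equation}
This gives (1) for $m=p^2$. The left side of (1) counts the solutions of $u_1+u_2\equiv u_3+u_4\pmod m$ in $U$, so it does not increase with $n$.

In terms of Kloosterman sums, $\kappa(k)=m^{-1}\sum_uS(u,k\overline N;m)$. These sums vanish if $p\mid k$, and are at most $2\sqrt m$ in size. This proves the first bound in (2), and also the second when $n\ge2$. For $m=p^2$ and $p\nmid k$, Sali\'e's evaluation \cite[Chapter 12]{ik} gives
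\[
\kappa(k)=\frac1p\sum_{x^2\in k\overline NU}e(2x/p^2).
\]
Here $x$ runs over one coset of $U$, so \eqref{eq:hbk} gives the second bound.

The square of the number in (3) is at most the sum of the divisor function over the integers up to $Y^2$ in another coset. This is $\ll Y^\eps p(1+Y^2/m)$.

By Parseval's identity, $\sum_{k\bmod m}|\beta(k)|^2\le p-1$. Since $|\beta|\le2$, this gives (4). The function $\kappa$ is constant on cosets of $U$, so the sum of $|\kappa|^2$ over the cosets is at most $1$. Now (5) follows from (2) and (3).
\end{proof}

For $h=\sum c(k)q^k\in S_2(\Gamma_1(N))$, define
\[
\xi(h)=\frac{2\pi}m\sideset{}{^*}\sum_aH(a)\int_0^\infty h(a/m+it)\,dt .
\]
On the units, $H$ is a linear combination of faithful characters of $G_n$, because imprimitive characters modulo $m$ have Gauss sum zero. Therefore a newform $f$ with $\xi(f)\ne0$ belongs to $\mathcal F(N,p,n)$.

The usual transformation at the cusp $a/m$ is
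\[
h\Bigl(\frac am+it\Bigr)=\frac1{Nm^2t^2}\,h^*\Bigl(-\frac{\overline{aN}}m+\frac i{Nm^2t}\Bigr).
\]
Up to sign, $h^*=\sum c^*(k)q^k$ is obtained from $h$ by the diamond operator of $m$ and the Fricke involution. It does not depend on $a$, and $\|h^*\|=\|h\|$. If $h$ is a newform, then $h^*$ is a newform times a number of modulus one. Whenever $Y_1Y_2=Nm^2$, splitting the integral at $t=1/Y_1$ gives
\begin{equation}\label{eq:afe}
\xi(h)=A(h,Y_1)+B(h,Y_2),
\end{equation}
where
\[
A(h,Y)=\sum_k\frac{c(k)w(k)}ke^{-2\pi k/Y},\qquad
B(h,Y)=\sum_k\frac{c^*(k)\kappa(k)}ke^{-2\pi k/Y}.
\]

We apply $\xi$ to the Poincar\'e series
\begin{equation}\label{eq:poincare}
P=\frac1{4\pi}\sum_f\frac f{\|f\|^2}=e(z)+\sum_{c>0,\ N\mid c}P_c,\qquad
P_c(z)=\sum_{\substack{d\equiv\pm1\ (N)\\(c,d)=1}}\frac{e(\gamma z)}{(cz+d)^2}.
\end{equation}
Here $f$ runs over the newforms, and $\gamma\in\mathrm{SL}_2(\Z)$ has bottom row $(c,d)$; see \cite[\S5.7]{rankin} for weight $2$. The $k$-th Fourier coefficient of $P_c$ is
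\[
-2\pi\sqrt k\,c^{-1}S^\pm(1,k;c)\,J_1(4\pi\sqrt k/c),
\]
where $S^\pm$ is the Kloosterman sum restricted to $d\equiv\pm1\pmod N$. Detect this condition by additive characters and apply Weil's bound. It follows that the coefficient is
\begin{equation}\label{eq:weil}
\ll kc^{-3/2+\eps}.
\end{equation}
Taking $k=1$, we see that $\sum_f\|f\|^{-2}\ll1$, and so $\|P\|\ll1$.

\begin{lemma}\label{lem:moments}
Under the hypotheses of Theorem \ref{thm:count},
\[
\xi(P)=1+o(1)\qquad\text{and}\qquad\sum_f\frac{|\xi(f)|^2}{\|f\|^2}\ll N^\eps Q,
\]
where $o(1)$ tends to zero as $p\to\infty$, uniformly in $N$ and $n$.
\end{lemma}

\begin{proof}
Note that $p\le N^{7/3}$. For $1\le Y\le m\sqrt N$, Lemma \ref{lem:sums}(4) and $m\geq p^2$ give
\begin{equation}\label{eq:Q}
\frac{\Delta(Y)}Y\sum_{k\le Y}|\beta(k)|^2\ll Q\qquad(\beta=w,\kappa).
\end{equation}

\emph{Case 1: $m\le(pN)^{12}$.} Take $Y_1=Y_2=m\sqrt N$ in \eqref{eq:afe}. By \eqref{eq:dyadic} and \eqref{eq:Q}, we have $|\xi(h)|^2\ll N^\eps Q\|h\|^2$ for all $h$. This is equivalent to the second assertion.

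For the first assertion, take $Y_2=p^{4/3}$ and $Y_1=Nm^2p^{-4/3}$. For $Y\le Y_2$, Lemma \ref{lem:sums}(5) gives
\[
\frac{\Delta(Y)}Y\sum_{k\le Y}|\kappa(k)|^2\ll p^\eps\bigl(p^{-1/4}+p^{1/6}N^{-1/2}+p^{5/6}N^{-2}\bigr)\ll p^{-1/42+\eps}.
\]
So $B(P,Y_2)=o(1)$, by \eqref{eq:dyadic}.

We write $A(P,Y_1)$ as an integral over $t\ge1/Y_1$, and insert \eqref{eq:poincare}. The term $e(z)$ contributes $1+o(1)$, by \eqref{eq:w}. By \eqref{eq:weil}, the terms with $c>Y_1^6$ and the range $t>p$ contribute $o(1)$. What remains is
\[
\ll\frac1m\sideset{}{^*}\sum_a|H(a)|R(a),\qquad
R(a)=\sum_{c,d}r,\qquad r=\int_{1/Y_1}^p\frac{e^{-2\pi\operatorname{Im}\gamma z}}{|cz+d|^2}\,dt,
\]
with $z=a/m+it$.

Put $l=ca+dm$, so that $|cz+d|^2=(l/m)^2+c^2t^2$. We have $l\equiv\pm m\not\equiv0\pmod N$. Since $r\le pm^2/l^2$, we may discard the terms with $|l|$ larger than a fixed power of $N$. Moreover,
\begin{equation}\label{eq:r}
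r\ll\min\Bigl(1,\ \frac m{c|l|},\ \frac{Y_1}{c^2}\Bigr).
\end{equation}
The last two bounds follow by dropping the exponential. For the first, $r$ is at most the integral of $e^{-2\pi\operatorname{Im}z'}|dz'|$ over a semicircle with endpoints on the real line. That integral is bounded independently of the radius.

For $C<c\le2C$, the reduced fractions $-d/c$ are $\gg C^{-2}$ apart. So, for fixed $a$, only $O(1+\rho)$ of them satisfy $c|l|/m\le\rho$. Summing \eqref{eq:r} over dyadic $C$ and $\rho$ gives
\begin{equation}\label{eq:sup}
R(a)\ll N^\eps .
\end{equation}

We next average over $a$. Put $b=\gcd(c,m)$, a power of $p$. A pair $(c,l)$ occurs for at most $b$ values of $a$, and only if $b\mid l$. For fixed $b$, the integer $c$ is a multiple of $Nb$, and $l/b$ lies in one of two classes modulo $N$. At most four such $l$ have $|l/b|<N$. By the first and third bounds in \eqref{eq:r}, they contribute
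\[
\ll b\sum_{Nb\mid c}\min(1,Y_1/c^2)\ll\sqrt{Y_1}/N
\]
to $\sum_aR(a)$. By the second bound, the other $l$ contribute $\ll mN^{-2+\eps}$. There are $O(\log N)$ values of $b$. Hence
\begin{equation}\label{eq:mean}
\frac1m\sideset{}{^*}\sum_aR(a)\ll N^\eps\bigl(N^{-2}+N^{-1/2}p^{-2/3}\bigr).
\end{equation}
Now apply H\"older's inequality with exponents $4$ and $4/3$. Lemma \ref{lem:sums}(1), \eqref{eq:sup} and \eqref{eq:mean} give
\[
\frac1m\sideset{}{^*}\sum_a|H(a)|R(a)\ll N^\eps\bigl(p^{5/8}N^{-3/2}+p^{1/8}N^{-3/8}\bigr)\ll N^{-1/24+\eps}.
\]
This finishes Case 1.

\emph{Case 2: $m>(pN)^{12}$.} Take $Y_2=m^{1/2}$ and $Y_1=Nm^{3/2}$. Let $\xi_0(h)$ be the part of $A(h,Y_1)$ with $k\le Z=(pN)^3$. For a newform $f$ we have $a_k(f)/k\ll k^{-2/5}$. So \eqref{eq:w} and Lemma \ref{lem:sums}(2) give
\[
\xi(f)-\xi_0(f)\ll pZ^{-2/5}+pY_1^{3/5}/m+pm^{-1/5}\ll p^{-1/5}.
\]
Since $\sum_f\|f\|^{-2}\ll1$, it suffices to prove both assertions for $\xi_0$. The second follows from \eqref{eq:dyadic} and \eqref{eq:Q}, as before. For the first, \eqref{eq:w} and Lemma \ref{lem:sums}(3) give $\sum_{k\le Z}|w(k)|\ll N^\eps p^{1/2}$. By \eqref{eq:weil},
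\[
\xi_0(P)=w(1)e^{-2\pi/Y_1}+O(p^{1/2}N^{-3/2+\eps})=1+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By Lemma \ref{lem:moments} and Cauchy's inequality,
\[
1\ll\Bigl|\sum_f\frac{\xi(f)}{\|f\|^2}\Bigr|^2\ll N^\eps Q\sum_{f\in\mathcal F(N,p,n)}\|f\|^{-2}.
\]
The bound $\|f\|^2\gg N^{2-\eps}$ of Hoffstein and Lockhart \cite{hl} completes the proof.
\end{proof}

\section{Bounding Torsion}\label{sec:bounding}

Let $E/F$ have a point of prime order $N\ge11$. This gives a point $x\in Y_1(N)(F)$, and $x$ is not rational by Mazur's theorem. So there is an $n\ge1$ such that $x$ is defined over $F_n$ but not over $F_{n-1}$. We keep this notation in the two proofs below.

\begin{proposition}\label{prop:good}
Let $p$ be sufficiently large. If $E/F$ has a point of prime order $N\ge p^{3/7}$ with $N\neq p$, then $E$ has good reduction at $\p$, and $N\le(1+\sqrt p)^2$.
\end{proposition}

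\begin{proof}
By Theorem \ref{thm:count}, the set $\mathcal F(N,p,n)$ is not empty. By Proposition \ref{prop:cusp}, the point $x$ does not reduce to a cusp. Since $Y_1(N)$ is a fine moduli scheme over $\Z_p$, the curve $E$ has good reduction $\widetilde E$. Then $N$ divides $\#\widetilde E(\F_p)\le(1+\sqrt p)^2$.
\end{proof}

This proves Theorem \ref{thm:upper}. For smaller $N$ we allow an exceptional set of primes.

\begin{proposition}\label{prop:middle}
Let $0<\delta<1/2$. Consider the primes $p$ such that $Y_1(N)(\Q_{\infty,p})\ne\emptyset$ for some prime $N$ with $p^{3/7}\le N\le p^{1-\delta}$. The number of them in $(X,2X]$ is
\[
\ll X^\eps\bigl(X^{1-\delta/2}+X^{11/14}\bigr).
\]
\end{proposition}

\begin{proof}
We may take $X$ large. Let $(p,N)$ be such a pair, and let $f\in\mathcal F(N,p,n)$. Suppose that $K_f\cap\Q(\mu_{p^\infty})=\Q$. By Theorem \ref{thm:kato}(2), we then have $L(f,\psi,1)\ne0$ for every faithful $\psi$. Proposition \ref{prop:all} contradicts the choice of $n$.

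So $K_f$ contains a nontrivial subfield of $\Q(\mu_{p^\infty})$. Every prime of $K_f$ above $p$ is then ramified, and
\[
\operatorname{ord}_p(\operatorname{disc}K_f)\ge[K_f:\Q]/2 .
\]
By Theorem \ref{thm:count}, the prime $p$ contributes $\gg N^{2-\eps}/Q$ to the sum in Lemma \ref{lem:disc}. That sum is $\ll N^2\log N$. Thus each $N$ occurs with
\[
\ll X^\eps\bigl(1+(X/N)^{1/2}+XN^{-3/2}\bigr)
\]
primes $p\in(X,2X]$. Now sum over $X^{3/7}\le N\le(2X)^{1-\delta}$.
\end{proof}

This argument stops at $p^{1-\delta}$ because Lemma \ref{lem:disc} allows each level $N$ to spoil a few primes $p$. When $N$ is comparable to $p$, that is too many.

\section{Eliminating Possible Torsion}\label{sec:eliminating}

It remains to rule out the primes $11\le N<p^{3/7}$ and finitely many composite orders. Here $p$ is large compared with the level, and one newform will do. We use the elements of Mazur and Tate \cite{mt}. The argument is standard in the ordinary case. The other case follows Kurihara \cite{kurihara}.

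Let $f$ be a newform with character $\chi$ and level prime to $p$, and suppose that $L(f,1)\ne0$. For $x\in\Q$, put
\[
[x]=\frac{\pi}{L(f,1)}\int_0^\infty\bigl(f(x+it)+f(-x+it)\bigr)\,dt .
\]
Then $[0]=1$, and the numbers $[x]$ lie in $K_f$ and have bounded denominators \cite{shimura}. Write $a_p=a_p(f)$.

\begin{lemma}\label{lem:mt}
Suppose that $K_f$ has an unramified prime $\mathfrak P$ above $p$ such that
\begin{enumerate}
\item every $[x]$ is integral at $\mathfrak P$,
\item $(a_p-1)(a_p-\chi(p))\notin\mathfrak P$, and
\item $a_p$ and $1+\chi(p)$ do not both lie in $\mathfrak P$.
\end{enumerate}
Then $L(f,\psi,1)\ne0$ for every $n\ge1$ and every faithful character $\psi$ of $G_n$.
\end{lemma}

\begin{proof}
For $n\geq0$, let $\theta_n=\sum_a^*[a/p^{n+1}]\,\sigma_a$, where $\sigma_a$ is the class of $a$ in $G_n$. For $n\geq1$ and faithful $\psi$, the number $\psi(\theta_n)$ is a nonzero multiple of $L(f,\bar\psi,1)$. Let $\operatorname{pr}$ be the projection to the previous layer, and let $\nu$ send a group element to the sum of its preimages. The relation
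\[
a_p[x]=\sum_{j\bmod p}[(x+j)/p]+\chi(p)[px]
\]
gives
\begin{gather*}
\theta_0=a_p-1-\chi(p),\qquad \operatorname{pr}\theta_1\equiv(a_p-1)(a_p-\chi(p))\pmod p,\\
\operatorname{pr}\theta_{n+1}=a_p\theta_n-\chi(p)\,\nu\theta_{n-1}\qquad(n\ge1).
\end{gather*}

Modulo $\mathfrak P$, the group ring of $G_n$ is $\F[t]/(t^{p^n})$, where $\F$ is the residue field. Let $\lambda_n$ be the order of vanishing of $\theta_n$ at $t=0$. We claim that $\lambda_n<p^{n-1}$ for $n\ge1$.

If $a_p\notin\mathfrak P$, the augmentation of $\theta_n$ is $a_p^{n-1}\operatorname{pr}\theta_1\ne0$ modulo $\mathfrak P$, so $\lambda_n=0$. If $a_p\in\mathfrak P$, then $\lambda_0=\lambda_1=0$ by (2) and (3). The map $\nu$ into the group ring of $G_n$ is multiplication by $t^{p^n-p^{n-1}}$. By induction, $\lambda_{n+1}=p^n-p^{n-1}+\lambda_{n-1}<p^n$. This proves the claim.

The $p^n$-th cyclotomic polynomial is irreducible over the completion at $\mathfrak P$, which is unramified. So $\psi(\theta_n)=0$ would imply that this polynomial divides $\theta_n$. Then $\lambda_n\ge p^n-p^{n-1}$, contrary to the claim.
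\end{proof}

\begin{proposition}\label{prop:small}
Let $N=11$, or let $N\ge17$ be prime. Then $Y_1(N)(\Q_{\infty,p})=\emptyset$ for all but $O(N\log N)$ primes $p$.
\end{proposition}

\begin{proof}
Let $\ell$ be a prime dividing the numerator of $(N-1)/12$. By \cite[II.18]{mazur77}, there is a newform $f$ on $\Gamma_0(N)$ with $L(f,1)\ne0$ and $a_p\equiv1+p$ modulo a prime above $\ell$, for all $p\ne N$. In particular $a_p\neq1$ for $p\ne\ell,N$. Put $D=[K_f:\Q]$.

Each $[x]$ is an integral combination of the values of this modular symbol on the $N+1$ Manin symbols. One of those values is $\pm[0]$. The vector of values is determined up to a scalar by the Manin relations, the symmetry under $x\mapsto-x$, and the equations $T_k=a_k(f)$ for $k<N$. The coefficients of this linear system are algebraic integers whose conjugates are $N^{O(1)}$. By Cramer's rule, the $[x]$ have a common denominator in $K_f$ whose norm is $\exp(O(DN\log N))$.

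Hence, for all but $O(N\log N)$ primes $p$, the primes above $p$ that divide this denominator have total degree less than $D/4$. By Lemma \ref{lem:disc}, only $O(N\log N)$ primes ramify in $K_f$. Discard both sets, and also the primes $p\le\max(N,23)$.

The norm of $a_p-1$ is nonzero and at most $(1+2\sqrt p)^D<p^{3D/4}$ in size. So the primes above $p$ that divide $a_p-1$ have total degree less than $3D/4$. Some prime $\mathfrak P$ therefore satisfies the hypotheses of Lemma \ref{lem:mt}. Proposition \ref{prop:all} gives $X_1(N)(F)=X_1(N)(\Q)$, and this set consists of cusps.
\end{proof}

\begin{proposition}\label{prop:composite}
Let $X$ be one of the curves
\[
\begin{array}{ll}
X_1(M), & M=13,14,15,16,18,21,25,27,35,49,\\
X_0(M), & M=20,24 .
\end{array}
\]
For a set of primes $p$ of density one, $X(\Q_{\infty,p})$ consists of cusps.
\end{proposition}

\begin{proof}
In each case $X(\Q)$ consists of cusps \cite{ligozat,mazur77}. There is a newform $f$ of level $M$ on $X$ with $L(f,1)\ne0$ and the following properties \cite{lmfdb}.
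\[
\begin{array}{|c|l|}\hline
M & \text{the form } f\\ \hline
14,15,20,21,24,27,35,49 & K_f=\Q\text{ and }\chi=1\\
25 & \chi\text{ has order }5\\
13,16,18 & K_f\text{ is imaginary quadratic, and }f\text{ has no CM}\\ \hline
\end{array}
\]
By Proposition \ref{prop:all}, it suffices to check the hypotheses of Lemma \ref{lem:mt} for almost all $p$. For large $p$, every $\mathfrak P$ is unramified and satisfies (1). We use the fact that the primes with $a_p=c$ have density zero if $c\neq0$, or if $f$ has no CM \cite{serre81}.

For large $p$, condition (3) can fail only if $\chi(p)=-1$, and hence only in the last row. Then $\bar a_p=-a_p$. So $a_p\in\mathfrak P$ implies $p\mid a_p$, and therefore $a_p=0$. These primes have density zero.

Suppose that (2) fails for every $\mathfrak P$. Then $(a_p-1)(a_p-\chi(p))=p\beta$, where $\beta$ is an integer of $K_f$ with bounded conjugates. There are finitely many possibilities for the pair $(\beta,\chi(p))$. If $\beta=0$, then $a_p=1$ or $\chi(p)$, and these primes have density zero. If $\beta\neq0$, then $(1-\chi(p))^2+4\beta p$ is a square in $K_f$. This puts $p$ in a thin set, which has $O(Y^{1/2}\log Y)$ integers up to $Y$ \cite[Chapter 13]{serremw}.
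\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Summing Proposition \ref{prop:small} over $N<(2X)^{3/7}$ excludes $O(X^{6/7+\eps})$ primes $p\le2X$. Together with Propositions \ref{prop:middle} and \ref{prop:composite}, this gives a set $\mathcal P_\delta$ of large primes, of density one, with two properties. For $p\in\mathcal P_\delta$, no elliptic curve over $F$ has a point of prime order $N$ with $11\le N\le p^{1-\delta}$. Also, the curves in Proposition \ref{prop:composite} have only cusps over $F$.

Let $p\in\mathcal P_\delta$, and let $T$ be the part of $E(F)_\tors$ supported at $2,3,5,7$. Then $T$ has no element of order
\[
14,\ 15,\ 16,\ 18,\ 20,\ 21,\ 24,\ 25,\ 27,\ 35\ \text{or}\ 49 .
\]
So its exponent is at most $10$ or equal to $12$. Since $F$ is real, $T$ is cyclic or of the form $\Z/2\Z\times\Z/2M\Z$. If $M=5$ or $6$, a curve $2$-isogenous to $E$ has a cyclic isogeny of degree $20$ or $24$ over $F$, which is excluded. Thus $T\in\Phi(1)$.

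Suppose that another prime $N\ne p$ divides $\#E(F)_\tors$. Then $N>p^{1-\delta}$. By Proposition \ref{prop:good}, the curve has good reduction, so its prime-to-$p$ torsion embeds in $\widetilde E(\F_p)$. This group has order at most $(1+\sqrt p)^2<p^{2-2\delta}$. Hence the prime-to-$p$ torsion is $T\times\Z/N\Z$.

Finally, let $\mathcal S$ be the set of $p$ for which some curve over $F$ with good supersingular reduction has a point of prime order $N\ge11$ with $N\neq p$. Then $N\mid p+1$. Fix $0<\eta<1/4$. If $p\in\mathcal S\cap\mathcal P_\eta$ and $p\le X$, then $p+1=kN$ with $k\le2X^\eta$. By the upper bound sieve \cite[Theorem 3.12]{hr}, the number of such $p$ is
\[
\ll\frac X{(\log X)^2}\sum_{k\le2X^\eta}\frac1{\phi(k)}\ll\frac{\eta X}{\log X}
\]
for large $X$. As $\eta$ is arbitrary, $\mathcal S$ has density zero. The set $\mathcal P_\delta\setminus\mathcal S$ has the required properties.
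\end{proof}

\section{Examples}\label{sec:examples}

Every group in the first row of Theorem \ref{thm:main} occurs for every $p\ge11$. Indeed, by Theorem \ref{thm:cdkn} one may take a curve over $\Q$ with that torsion subgroup.

For $N=11$ there is one newform. It has rational coefficients, and its symbols $[x]$ lie in $\frac12\Z$. For $p\ge7$, the congruence $a_p\equiv1\pmod p$ forces $a_p=1$. If also $p\neq11$, this contradicts $a_p\equiv1+p\pmod5$. Lemma \ref{lem:mt} and Proposition \ref{prop:all} then show that no elliptic curve over $\Q_{\infty,p}$ has a point of order $11$.

For $N=23$, the newforms on $\Gamma_0(N)$ have coefficient field $\Q(\sqrt5)\subset\Q(\mu_5)$. So the intersections that appear in Proposition \ref{prop:middle} can be nontrivial even at prime level. By that proof, a group in the second row of Theorem \ref{thm:main} with $N<p$ would force $K_f\cap\Q(\mu_{p^\infty})\ne\Q$ for $\gg N^{2-\eps}/Q$ newforms on $\Gamma_1(N)$. We do not know how to rule this out.

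\begin{thebibliography}{99}

\bibitem{cdkn} M. Chou, H. B. Daniels, I. Krijan, F. Najman, {\em Torsion groups of elliptic curves over the $\Z_p$-extensions of $\Q$}, New York J. Math. 27 (2021), 99--123.

\bibitem{duke} W. Duke, {\em The critical order of vanishing of automorphic $L$-functions with large level}, Invent. Math. 119 (1995), 165--174.

\bibitem{hr} H. Halberstam, H.-E. Richert, {\em Sieve Methods}, Academic Press, 1974.

\bibitem{hbk} D. R. Heath-Brown, S. Konyagin, {\em New bounds for Gauss sums derived from $k$th powers, and for Heilbronn's exponential sum}, Q. J. Math. 51 (2000), 221--235.

\bibitem{hl} J. Hoffstein, P. Lockhart, {\em Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994), 161--181.

\bibitem{ik} H. Iwaniec, E. Kowalski, {\em Analytic Number Theory}, Amer. Math. Soc., 2004.

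\bibitem{il} H. Iwaniec, X. Li, {\em The orthogonality of Hecke eigenvalues}, Compos. Math. 143 (2007), 541--565.

\bibitem{kato} K. Kato, {\em $p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004), 117--290.

\bibitem{kurihara} M. Kurihara, {\em On the Tate Shafarevich groups over cyclotomic fields of an elliptic curve with supersingular reduction I}, Invent. Math. 149 (2002), 195--224.

\bibitem{ligozat} G. Ligozat, {\em Courbes modulaires de genre 1}, M\'em. Soc. Math. France 43 (1975).

\bibitem{lmfdb} The LMFDB Collaboration, {\em The L-functions and modular forms database}, \texttt{https://www.lmfdb.org}.

\bibitem{mazur77} B. Mazur, {\em Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977), 33--186.

\bibitem{mazur78} B. Mazur, {\em Rational isogenies of prime degree}, Invent. Math. 44 (1978), 129--162.

\bibitem{mt} B. Mazur, J. Tate, {\em Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987), 711--750.

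\bibitem{merel} L. Merel, {\em Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996), 437--449.

\bibitem{rankin} R. A. Rankin, {\em Modular Forms and Functions}, Cambridge Univ. Press, 1977.

\bibitem{ribet} K. Ribet, {\em Torsion points of abelian varieties in cyclotomic extensions}, Enseign. Math. 27 (1981), 315--319.

\bibitem{rohrlich} D. Rohrlich, {\em On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984), 409--423.

\bibitem{serre81} J.-P. Serre, {\em Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981), 123--201.

\bibitem{serremw} J.-P. Serre, {\em Lectures on the Mordell--Weil Theorem}, Vieweg, 1989.

\bibitem{shimura} G. Shimura, {\em On the periods of modular forms}, Math. Ann. 229 (1977), 211--221.

\bibitem{thorne} J. A. Thorne, {\em Elliptic curves over $\Q_\infty$ are modular}, J. Eur. Math. Soc. 21 (2019), 1943--1948.

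\end{thebibliography}

\end{document}
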